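\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\rirr}{r_{\mathrm{irr}}}
\newcommand{\mb}{\overline{m}}
\newcommand{\Probe}{\textnormal{\textsf{Probe}}}
\newcommand{\Clean}{\textnormal{\textsf{Cleanup}}}

\title{The Sharp Threshold for Sampling in the Local Lemma Regime}
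\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the threshold of the sampling Lov\'asz local lemma for atomic constraints, including its leading constant. Suppose that each constraint is violated with probability at most $p$ and shares variables with at most $D$ others. For every $\zeta>0$ and all large $D$, we sample almost uniform solutions in polynomial time whenever
\[
pD^2\le 4\e^2-\zeta .
\]
The degree of the polynomial depends only on $\zeta$. The problem is known to be hard at $4\e^2+\zeta$, and the best previous condition was $p(D+1)^2\le 1/(4\e)$. The result also holds for arbitrary constraints on at most $D^{c}$ variables, for an absolute constant $c>0$. It applies to CNF formulas and hypergraph colorings, and it gives an FPRAS for the number of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Consider a constraint satisfaction problem (CSP) in which a uniformly random assignment violates each constraint with probability at most $p$, and each constraint shares variables with at most $D$ others. If $\e p(D+1)\le1$, then a solution exists by the Lov\'asz local lemma (LLL)~\cite{EL75}, and one can be found efficiently~\cite{MT10}. The \emph{sampling LLL} asks how small $p$ must be before an almost uniform solution can be generated efficiently.

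This question goes back to Guo, Jerrum and Liu~\cite{GJL19} and Moitra~\cite{Moi19}. Following a fast sampler for CNF formulas~\cite{FGYZ20}, Feng, He and Yin~\cite{FHY20} treated all CSPs whose constraints are \emph{atomic}, meaning that each forbids a single configuration. Their condition was $pD^{350}\lesssim1$. The exponent was reduced in~\cite{JPV21,HSW21,HWY22}, and Wang and Yin~\cite{WY24} brought it close to $2$ for large domains. Recently Liu, Wang, Yin, Zhang and Zhou~\cite{LWYZZ26} obtained counting and sampling algorithms for general CSPs under
\begin{equation}\label{eq:previous}
4\e\,p(D+1)^2\le1 .
\end{equation}
Achlioptas~\cite{Ach26} and Jain, Mizgerd and Pham~\cite{JMP26} gave other samplers at this scale, together with asymmetric versions.

In the other direction, sampling becomes hard at $pD^2\approx4\e^2$, because the hard-core model can be written as a CSP; see~\cite{BGGGS19} and~\cite[Appendix~A]{LWYZZ26}. So the exponent $2$ is correct, but the location of the threshold has been known only within a factor of $16\e^3\approx321$.

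\subsection{Our results}
We show that the hardness bound is the truth. Put $\tau=\lfloor D^{1/2500}\rfloor$. Call a constraint \emph{narrow} if it has at most $\tau$ variables, or if it forbids at most $2^{\tau/2}$ configurations. Atomic constraints are narrow, whatever their width and domain sizes. Constraints are given as lists of forbidden configurations, and $|\Phi|$ denotes the length of the input.

\begin{theorem}\label{thm:main}
For every $0<\zeta<1$ there are a number $D_0$ and an algorithm with the following property. Let $D\ge D_0$, and let $\Phi$ be a CSP formula with narrow constraints, dependency degree at most $D$ and violation probabilities at most $p$, where
\begin{equation}\label{eq:main}
pD^2\le4\e^2-\zeta .
\end{equation}
Given $\Phi$, $D$ and $0<\epsilon<1$, the algorithm outputs an assignment whose distribution is within total variation distance $\epsilon$ of the uniform distribution on the solutions of $\Phi$. Its running time is $(|\Phi|/\epsilon)^{O(1/\zeta)}$, with an absolute constant in the exponent.
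\end{theorem}

The degree, the widths and the domain sizes may all grow with the input. The constant $4\e^2$ is optimal by the following known fact, whose short derivation we recall in Section~\ref{sec:main}.

\begin{proposition}[see \cite{BGGGS19,LWYZZ26}]\label{prop:hard}
Let $\zeta>0$ and let $D$ be sufficiently large. Unless $\mathbf{NP}=\mathbf{RP}$, there is no polynomial-time almost uniform sampler under the condition $pD^2\le4\e^2+\zeta$, even for atomic constraints on two variables.
\end{proposition}

For the two standard applications we obtain the following.

\begin{corollary}\label{cor:app}
Fix $0<\zeta<1$. There are polynomial-time almost uniform samplers for
\begin{itemize}
\item solutions of $k$-CNF formulas in which each clause meets at most $(2\e-\zeta)2^{k/2}$ others, for all sufficiently large $k$;
\item proper $q$-colorings of $k$-uniform hypergraphs in which each edge meets at most $(2\e-\zeta)q^{(k-1)/2}$ others, whenever $q^{k-1}$ is sufficiently large.
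\end{itemize}
\end{corollary}

The first bound is tight for even $k$, where sampling is hard at dependency degree $2\e\cdot2^{k/2}$~\cite[Appendix~A]{LWYZZ26}.

\subsection{Implications for approximate counting}\label{sec:count}
The hypotheses of Theorem~\ref{thm:main} are preserved when constraints are deleted. Insert the constraints one at a time. Each insertion retains at least half of the solutions (Lemma~\ref{lem:safe}), and the retained fraction can be estimated from samples. Multiplying the estimates gives an FPRAS for the number of solutions throughout the range~\eqref{eq:main}.

\subsection{Technique overview}
We insert constraints one at a time, following Wang and Yin~\cite{WY24}. To compare the distributions before and after inserting $c$, reveal an assignment that violates $c$ and delete the affected constraints one by one. Each deletion is a smaller comparison of the same kind, as in Weitz's recursion~\cite{Wei06}. The task is to prove that this recursion contracts up to $4\e^2$.

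The two factors in this constant have different sources. The factor $\e^2$ comes from the requirement that the neighbors of $c$ be satisfied. If their conditional violation probabilities sum to $t$, they are all satisfied with probability at most $\e^{-t}$, and $t\e^{-t}\le1/\e$. We use this through a square-root potential, as in the analysis of the hard-core model in~\cite{SSSY17}. The factor $4$ comes from a variance estimate. A neighbor of $c$ that meets $k$ other neighbors of $c$ is correlated with only those $k$, and it has at most $D-k$ new neighbors of its own. The estimate involves the product $k(D-k)\le D^2/4$.

These two estimates suffice only while the partially assigned constraints are spread thinly. To keep them so, we reveal further variables, and this can set off large cascades. We give each branch of the recursion a \emph{cost} $\kappa$ that records such events. The recursion contracts when branches are discounted by $\e^{-\kappa/\tau}$, and it grows by at most $D^2$ per level when they are inflated by $\e^{\kappa}$. Since $\tau\gg\log D$, H\"older's inequality removes the discount at almost no loss.

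Finally, we turn the recursion into a Markov chain that needs no partition functions. For this step we adapt the method of Jain, Mizgerd and Pham~\cite{JMP26}. The auxiliary copies of the solution space, the recorded local assignments, the heavily weighted output copy and the Dirichlet form argument all come from their paper. Achlioptas~\cite{Ach26} also views an insertion as a flow. Both papers use the $2$-tree expansion of~\cite{LWYZZ26} or a variant of it, which our recursion replaces.

\subsection{Open problems}
We expect Theorem~\ref{thm:main} to hold without narrowness, but we have not proved this. For constraints that are not narrow, \eqref{eq:previous} remains the best condition known to us. Our running time is a fixed polynomial, whereas the samplers of~\cite{FHY20,LWYZZ26} take close to linear time in their smaller ranges. It is open whether that is possible up to $4\e^2$. Also, our $D_0$ is enormous, and we have not optimized any exponent. The exact threshold for a given small $D$ is unknown.

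\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:exp} defines the recursion and states the three estimates on it. Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:main} deduces the main results. The estimates are proved in Sections~\ref{sec:contr} and~\ref{sec:growth}.

\section{Models and preliminaries}\label{sec:prelim}

\subsection{CSP formulas and residual formulas}
A CSP formula $\Phi=(V,(Q_v)_{v\in V},\C)$ has independent uniform variables with $|Q_v|\ge2$. A constraint $b\in\C$ depends on the variables $\vbl(b)$, and $B_b$ is the event that it is violated. Two distinct constraints are \emph{neighbors} if they share a variable.

Throughout, $\Phi$ satisfies the hypotheses of Theorem~\ref{thm:main} and $D$ is large in terms of $\zeta$. As $p$ is only an upper bound, we take $p=(4\e^2-\zeta)/D^2$, so $28\le pD^2\le30$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and $o(1)$ tends to zero as $D\to\infty$, uniformly in everything else. Logarithms are to base $2$. We set
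\[
\lambda_0=\frac{\tau^{-60}}D,\qquad \lambda_1=\frac{\tau^{90}}D,\qquad
\lambda_2=\frac{\tau^{160}}D,\qquad \lambda_3=\frac{\tau^{800}}D,\qquad \rho=\tau^{58}p .
\]

A \emph{residual formula} is a pair $F=(\sigma,S)$, where $\sigma$ is a partial assignment and $S\subseteq\C$. Its solutions are the full assignments that extend $\sigma$ and satisfy $S$, and $\mu_F$ is the uniform distribution on them. For $c\notin S$, write $F+c=(\sigma,S\cup\{c\})$. Define
\[
z(F)=\frac{\Pr[S\text{ is satisfied}\mid\sigma]}{\Pr[\C\text{ is satisfied}]},
\qquad r(F,c)=\mu_F(B_c)=1-\frac{z(F+c)}{z(F)} .
\]
A variable is \emph{free} if $\sigma$ does not assign it. The \emph{mass} of a constraint $b$ is $m_F(b)=\Pr[B_b\mid\sigma]$, and $\mb_F(b)=\max(m_F(b),p)$. We use narrowness only through the following consequence:
\begin{equation}\label{eq:narrow}
\text{if $b$ has $j>\tau$ free variables, then } m_F(b)\le2^{-j/2}\le p .
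\end{equation}

A constraint of $S$ is \emph{fresh} if all its variables are free, and \emph{pinned} otherwise. It is \emph{active} if its mass exceeds $\lambda_0$. An active constraint is pinned and has at most $\tau$ free variables. The \emph{exposure} of a fresh constraint is the total mass of its active neighbors in $S$. The constraint is \emph{exposed} if its exposure exceeds $\lambda_2$.

\begin{definition}
A residual formula $F=(\sigma,S)$ is
\begin{itemize}
\item \emph{dead} if some constraint of $S$ has mass $1$;
\item \emph{safe} if it is not dead and, for every free variable, the constraints of $S$ containing it have total mass at most $\tau^{-2}$;
\item \emph{tidy} if every pinned constraint of $S$ is active, no fresh constraint is exposed, and, for every free variable, the active constraints containing it have total mass at most $2\lambda_3$.
\end{itemize}
\end{definition}

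Deleting constraints preserves safety, and $(\varnothing,\C)$ is safe.

Our procedures reveal free variables adaptively. An \emph{outcome} is the partial assignment $\beta$ seen during a run. It \emph{touches} the constraints of $S$ that contain a variable of $\beta$. We write $F^\beta=(\sigma\cup\beta,S)$, and $P(\beta)$ for the probability of $\beta$ under independent uniform values. Thus
\[
\mu_F(\beta)=P(\beta)\,z(F^\beta)/z(F).
\]
When the revealed values are independent and uniform, the mass of each constraint is a martingale.

\subsection{Lov\'asz local lemma}
We use the following standard form.

\begin{theorem}[\cite{EL75}; see the proof of {\cite[Lemma~5.1.1]{AS}}]\label{thm:lll}
Let $(B_b)$ be finitely many events determined by independent variables. Suppose that numbers $x_b\in(0,1)$ satisfy $\Pr[B_b]\le x_b\prod_{a}(1-x_a)$ for all $b$, where $a\neq b$ ranges over the events sharing a variable with $B_b$. Then with positive probability no event occurs. Moreover, conditioned on avoiding any set of other events, $B_b$ has probability at most $x_b$.
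\end{theorem}

\begin{lemma}\label{lem:safe}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Safe formulas have solutions. If $F+b$ is safe, then $r(F,b)\le2\mb_F(b)\le2\tau^{-2}$.
\item Deleting a set $W$ of constraints from a safe $F$ multiplies $z$ by at most $\exp(3\sum_{b\in W}\mb_F(b))$.
\item If all but $t$ members of $\C$ are fresh constraints of $F$, then $z(F)\le\e^{3pt}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a safe formula take $x_b=2\mb_F(b)$. These numbers sum to at most $3\tau^{-2}$ over the constraints containing a given free variable. So if $b$ has $j$ free variables, the product in Theorem~\ref{thm:lll} is at least $(1-3\tau^{-2})^j$. For $j\le\tau$ this is at least $1/2$. For $j>\tau$ it is at least $2^{-j/4}$, while $m_F(b)\le p2^{-j/4}$ by~\eqref{eq:narrow}. This proves (a), and (b) follows by deleting constraints one at a time. For (c), discard the pinned constraints, after which $\sigma$ is irrelevant, and apply (b) to $(\varnothing,\C)$.
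\end{proof}

\subsection{Markov chains}
Let $K$ be a lazy Markov chain on a finite set, reversible with respect to a probability distribution $\hat\pi$. Its Dirichlet form is
\[
\mathcal E(f)=\tfrac12\sum_{x,y}\hat\pi(x)K(x,y)(f(x)-f(y))^2=\langle f,(I-K)f\rangle_{\hat\pi}.
\]
The eigenvalues of $K$ lie in $[0,1]$. Hence, for every function $g$ with $|g|\le1$,
\begin{equation}\label{eq:dirichlet}
\mathcal E(K^Tg)\le\max_{0\le x\le1}(1-x)x^{2T}\le1/T .
\end{equation}
This does not require irreducibility.

\section{A constraint-wise recursion}\label{sec:exp}

A \emph{state} is a pair $(F,c)$, where $F=(\sigma,S)$, $c\notin S$ and $F+c$ is safe, together with a tag, \emph{tidy} or \emph{rough}. Any such pair may be tagged rough. The tag tidy is allowed only if $F$ is tidy and $\lambda_0<m_F(c)\le\lambda_3$. We will express the difference between $\mu_F$ and $\mu_{F+c}$ through other states.

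\subsection{Two revealing procedures}
Fix a state $(F,c)$ and write $r=r(F,c)$. Let $\N$ be the set of fresh neighbors of $c$ in $S$. Let $\A$ be the set of active constraints of $S$ that share a free variable with $c$. Both sets are defined in $F$ and do not change during a run. Each instruction to reveal a nonempty set of variables is one \emph{move}. Ties are broken by fixed orders.

\medskip\noindent\underline{\Probe}
\begin{enumerate}[label=(P\arabic*)]
\item Reveal the free variables of $c$. Stop if $c$ is satisfied or the state is rough.
\item For each $a\in\A$ in turn, reveal its remaining free variables.
\item Call a free variable \emph{crowded} if the members of $\N$ containing it have total current mass more than $\lambda_3$. While there is a crowded variable, reveal one, but do this at most $\lceil\tau^{92}/\lambda_3\rceil$ times.
\end{enumerate}

\medskip
An outcome $\alpha$ of \Probe{} is \emph{violating} if it violates $c$ and $F^\alpha$ is not dead. Let $M_\alpha$ be the total mass of $\N$ in $F^\alpha$, and let $M'_\alpha$ be the total mass in $F^\alpha$ of the other touched constraints. A violating outcome is \emph{regular} if the state is tidy, no crowded variable remains, and
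\[
M_\alpha\le\tau^{90},\qquad M'_\alpha\le\tau^{-60}.
\]
All other violating outcomes are \emph{irregular}. Let $\rirr$ be their total probability under $\mu_F$.

\medskip\noindent\underline{\Clean}. Repeat the following until the formula is dead or neither rule applies.
\begin{enumerate}[label=(C\arabic*)]
\item If some constraint of $S$ has mass more than $\lambda_1$, reveal its free variables.
\item Otherwise, if some free variable lies in at least $\tau^{90}$ active constraints, reveal it.
\end{enumerate}

\begin{lemma}\label{lem:small}
At a tidy state, \Probe{} makes at most $D\tau^{-700}$ moves, and every outcome $\alpha$ satisfies
\[
\sum_{b\text{ touched by }\alpha}\mb_F(b)\le\tau^{-540}
\qquad\text{and}\qquad \mu_F(\alpha)\le2P(\alpha).
\]
\end{lemma}

\begin{proof}
By tidiness, $|\A|\le2\tau\lambda_3/\lambda_0=2\tau^{861}$. Since $D\ge\tau^{2500}$, the bound on the number of moves follows. Steps (P1) and (P2) reveal at most $3\tau^{862}$ variables, and each contributes at most $2\lambda_3+(D+1)p$ to the sum. Their total is $O(\tau^{1662}/D)$. A variable revealed in (P3) belongs to a constraint that is fresh and unexposed in $F$, so it contributes at most $\lambda_2+(D+1)p$. These contributions total $O(\tau^{-548})$.

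Finally, $z(F^\alpha)$ is at most the value of $z$ after the touched constraints are deleted from $F$. Lemma~\ref{lem:safe}(b) bounds this by $2z(F)$.
\end{proof}

\subsection{Routes and children}
A \emph{route} of $(F,c)$ is an outcome $\beta$ of one of the following three types, for which $F^\beta$ is not dead. The type is part of the route. Each route has a \emph{coefficient} $a_\beta$.
\begin{itemize}
\item Type 1: a regular outcome of \Probe. Here $a_\beta=\mu_F(\beta)/(1-r)$.
\item Type 2: an irregular outcome of \Probe, extended by \Clean. Here $a_\beta=\mu_F(\beta)/(1-r)$.
\item Type 3: an outcome of \Clean{} run on $F$ itself. Here $a_\beta=\rirr\,\mu_F(\beta)/(1-r)$.
\end{itemize}
Splitting $\mu_F$ according to whether $c$ is violated gives, for any function $g$,
\[
(1-r)\bigl(\mu_F(g)-\mu_{F+c}(g)\bigr)=\sum_{\text{types }1,2}\mu_F(\beta)\bigl(\mu_{F^\beta}(g)-\mu_F(g)\bigr).
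\]
Also $\mu_F=\sum_{\text{type }3}\mu_F(\beta)\mu_{F^\beta}$. Therefore, for every number $y$,
\begin{equation}\label{eq:identity}
\begin{split}
\mu_F(g)-\mu_{F+c}(g)={}&\sum_{\text{type }1}a_\beta\bigl(\mu_{F^\beta}(g)-\mu_F(g)\bigr)\\
&+\sum_{\text{type }2}a_\beta\bigl(\mu_{F^\beta}(g)-y\bigr)-\sum_{\text{type }3}a_\beta\bigl(\mu_{F^\beta}(g)-y\bigr).
\end{split}
\end{equation}

We telescope each difference on the right. To do so, give each route a \emph{base} formula and a \emph{core} $S_\beta\subseteq S$.
\begin{itemize}
\item For type 1, the base is $F$. The core consists of the constraints that are neither touched by $\beta$ nor exposed in $F^\beta$.
\item For types 2 and 3, the base is $F^\circ$, obtained from $F$ by deleting all pinned constraints. The core consists of the constraints that are fresh and unexposed in $F^\beta$.
\end{itemize}
No core constraint is touched, so $z(\sigma\cup\beta,S_\beta)=z(\sigma,S_\beta)$. Let $\size(\beta)$ be the number of members of $\C$ that are not fresh constraints of $(\sigma\cup\beta,S_\beta)$.

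A route has two \emph{lists}. The \emph{forward list} starts from $F_0=F^\beta$, and the \emph{backward list} starts with $F_0$ equal to the base. In either case, enumerate the constraints of $F_0$ outside the core as $b_1,\dots,b_n$, and let $F_i$ be $F_0$ with $b_1,\dots,b_i$ deleted. The pairs $(F_i,b_i)$, for $1\le i\le n$, are \emph{children} of $(F,c)$. A child is specified by its route, list and index. The following children are tagged tidy, and all others are rough:
\begin{itemize}
\item in a forward list of type 1, those with $b_i\in\N$ active in $F^\beta$; these are the \emph{main} children;
\item in a forward list of type 2 or 3, those with $b_i$ active in $F^\beta$.
\end{itemize}
Each list is ordered so that its tidy children come last.

\begin{lemma}
Every child is a state.
\end{lemma}

\begin{proof}
The bases are safe because $F$ is. For type 1, the total mass at a free variable of $F^\beta$ is at most $3\lambda_3+(D+1)p+\tau^{-60}$. For types 2 and 3 it is at most $\tau^{90}\lambda_1+(D+1)\lambda_0$. So $F^\beta$ is safe as well.

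Let $(F_i,b_i)$ be tagged tidy. All exposed constraints and all inactive pinned constraints of $F^\beta$ occur earlier in the list, so they are absent from $F_i$. Deletions do not increase exposures. For types 2 and 3, the active mass at a free variable is at most $\tau^{90}\lambda_1\le\lambda_3$. For type 1, an active constraint of $F_i$ is either untouched or in $\N$. At a variable of a member of $\N$, the untouched active constraints have mass at most $\lambda_2$, because that member was unexposed in $F$. The members of $\N$ add at most $\lambda_3$. At other variables the bound $2\lambda_3$ is inherited from $F$. In all cases the mass of $b_i$ lies in $(\lambda_0,\lambda_3]$.
\end{proof}

For a backward list of type 2 or 3, let $\nu$ be its length. For any other list let $\nu=0$.

\begin{lemma}\label{lem:coef}
For either list of a route $\beta$ and every $0\le i\le n$,
\[
a_\beta\le4P(\beta)\,\frac{z(F_i)}{z(F)}\exp\Bigl(3p\nu-\sum_{j\le i}r(F_j,b_j)\Bigr).
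\]
\end{lemma}

\begin{proof}
Since $z(F_0)=z(F_i)\prod_{j\le i}(1-r(F_j,b_j))$, it suffices to treat $i=0$. We always have $a_\beta\le2P(\beta)z(F^\beta)/z(F)$, which settles forward lists. For a backward list of type 1, use Lemma~\ref{lem:small}. For types 2 and 3, Lemma~\ref{lem:safe}(b) gives $z(F^\beta)\le z(\sigma,S_\beta)\le\e^{3p\nu}z(F^\circ)$.
\end{proof}

\subsection{Three estimates}
For a constraint $b$ with $j$ free variables in $F$, put
\[
u_F(b)=\tau^{57}\min(j,\tau)\min(m_F(b),\lambda_0),\qquad
h_F(b)=\begin{cases}\rho+u_F(b)&\text{if $b$ is pinned},\\ \rho&\text{if $b$ is fresh}.\end{cases}
\]
Always $u_F(b)\le\tau^{-2}/D$. If $F$ is not dead, then its constraints satisfy
\begin{equation}\label{eq:h}
u_F(b)\ge\tau^{-3}/D\ \text{ if $b$ is active},\qquad
h_F(b)\ge\tau^{57}\,\mb_F(b)\ \text{ otherwise}.
\end{equation}
The \emph{cost} of the child $s'=(F_i,b_i)$ is
\[
\kappa(s')=\frac{\rho\nu}8+\sum_{j\le i}\bigl(r(F_j,b_j)+h_{F_0}(b_j)\bigr).
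\]
If $\beta$ is its route, write $a(s')=a_\beta$ and $P(s')=P(\beta)$. Let $x(s')=0$ for a main child and $x(s')=1$ for any other child.

For a tidy state $s=(F,c)$, define
\[
\psi(s)=\frac{\sqrt{m_F(c)\,(|\N|+D/\tau)}}{D},\qquad \val(s)=\sqrt{r(s)\,\psi(s)}.
\]
For a rough state let $\val(s)=\tau^{26}r(s)$. We have $\tau^{-31}/D\le\psi\le2\tau^{400}/D$ on tidy states, and hence $r\le D\cdot\val$ on all states.

\begin{lemma}[branching]\label{lem:branch}
For every tidy state $s$,
\[
\sum_{\text{main children }s'}P(s')\,\psi(s')\le\Bigl(\frac{D\sqrt p}2+o(1)\Bigr)\psi(s).
\]
\end{lemma}

\begin{lemma}[discounted contraction]\label{lem:contr}
For every state $s$,
\[
\sum_{\text{children }s'}a(s')\,\tau^{x(s')/2}\,\e^{-\kappa(s')/\tau}\,\val(s')\le\Bigl(1-\frac{\zeta}{150}\Bigr)\val(s).
\]
\end{lemma}

Fix $c_0\in\C$. The \emph{root} is the rough state $s_0=((\varnothing,\C\setminus\{c_0\}),c_0)$.

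\begin{lemma}[growth]\label{lem:growth}
There is a function $\Theta\ge1$ on states, with $\Theta(s_0)\le2$, such that every state $s$ satisfies
\[
\sum_{\text{children }s'}a(s')\,\e^{\kappa(s')}\,\Theta(s')\le D^2\,\Theta(s),
\qquad
\sum_{\text{routes }\beta}a_\beta\,\e^{\rho\,\size(\beta)/4}\le12\,\Theta(s).
\]
\end{lemma}

A \emph{path} $\gamma$ is a sequence of successive children starting from the root. Its length is $|\gamma|$. Let $a(\gamma)$ and $P(\gamma)$ be the products of $a$ and $P$ along it, and let $\kappa(\gamma)$ and $x(\gamma)$ be the sums of $\kappa$ and $x$. The values $r(\gamma)$ and $\Theta(\gamma)$ refer to its last state.

\begin{corollary}\label{cor:decay}
For every $j\ge0$,
\[
\sum_{|\gamma|=j}a(\gamma)\,\e^{\kappa(\gamma)}\,\Theta(\gamma)\le2D^{2j},
\qquad
\sum_{|\gamma|=j}a(\gamma)\,r(\gamma)\,\tau^{x(\gamma)/4}\le2D\Bigl(1-\frac\zeta{200}\Bigr)^j .
\]
\end{corollary}

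\begin{proof}
The first bound is Lemma~\ref{lem:growth} iterated. Since $\val(s_0)\le1$, iterating Lemma~\ref{lem:contr} gives
\[
\sum_{|\gamma|=j}a(\gamma)\,r(\gamma)\,\tau^{x(\gamma)/2}\,\e^{-\kappa(\gamma)/\tau}\le D(1-\zeta/150)^j .
\]
Combine this with the first bound by H\"older's inequality, with weights $\tau/(\tau+1)$ and $1/(\tau+1)$. The costs cancel, and $D^{2/(\tau+1)}=1+o(1)$.
\end{proof}

\section{The sampling algorithm}\label{sec:alg}

We build a Markov chain that turns a uniform solution of $\C\setminus\{c_0\}$ into an almost uniform solution of $\C$. Let $L\ge\log D$ be an integer, and put $R=D^2L$ and $x_{\max}=\lceil L/\log D\rceil$.

\subsection{The state space}
A \emph{sheet} $H$ is a labelled copy of the solution set of a residual formula $F_H=(\sigma_H,S_H)$, with a weight $\omega_H$. A point $(H,X)$ of the sheet has measure
\[
\pi(H,X)=\omega_H\,\frac{\Pr[X\mid\sigma_H]}{\Pr[\C\text{ is satisfied}]},
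\qquad\text{so that}\qquad \pi(H)=\omega_H\,z(F_H).
\]
Start with two sheets. The \emph{output sheet} has formula $(\varnothing,\C)$ and a large weight $\omega_{\mathrm{out}}$. The \emph{input sheet} has formula $(\varnothing,\C\setminus\{c_0\})$ and weight $1$, and it \emph{hosts} the empty path.

Suppose that a sheet hosts a path $\gamma$ with last state $(F,c)$. Call $\gamma$ \emph{open} if $|\gamma|<L$ and $x(\gamma)\le x_{\max}$. If $\gamma$ is open, add the following sheets.
\begin{itemize}
\item An \emph{auxiliary sheet}, with formula $F^\circ$ and weight $P(\gamma)$.
\item For each route $\beta$ of $(F,c)$ with $\size(\beta)\le R$, and each of its two lists, sheets with formulas $F_0,\dots,F_n$. They all have weight $P(\gamma)P(\beta)$. For $i\ge1$, the sheet of $F_i$ hosts $\gamma$ extended by the child $(F_i,b_i)$. We say that such a route is \emph{built}.
\end{itemize}

\subsection{The transitions}
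Sheets are joined by four kinds of \emph{links}. Only a swap changes the assignment $X$.
\begin{itemize}
\item \emph{Deletion.} Move between consecutive sheets $F_{i-1}$ and $F_i$ of a list, provided that $X$ satisfies $b_i$. The output and input sheets are joined in the same way, except that a move out of the output sheet is made only with probability $1/\omega_{\mathrm{out}}$.
\item \emph{Entry.} At the host of an open path, run the revealing procedure for a given type of route, reading the values from $X$. If the result is a built route, move to the first sheet of its forward list. The reverse move returns to the host.
\item \emph{Swap.} At the last sheet of the forward list of $\beta$, resample the variables of $\beta$ uniformly and move to the last sheet of the backward list. The reverse move overwrites these variables by $\beta$.
\item \emph{Exit.} At the first sheet of a backward list, move to the host of the parent path (type 1) or to its auxiliary sheet (types 2 and 3). For the reverse move, run the revealing procedure for the given type on new independent uniform values. If the result is a built route, move to the first sheet of its backward list.
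\end{itemize}
Each sheet has at most six available actions: two along its own route, three entries, and one reverse exit. An auxiliary sheet has just two reverse exits. The chain $K$ attempts each available action with probability $1/12$ and otherwise stays where it is.

The weights give detailed balance across every link. For deletions within a list and for entries, the two points have equal measure. For swaps, exits and the link to the output sheet, the ratio of the measures equals the probability of the random choice. So $K$ is lazy and reversible with respect to $\pi$.

Define the \emph{capacity} of a link as $12$ times the $\pi$-flow across it in one direction. The link to the output sheet has capacity $1$. Every other link belongs to a route, and its capacity equals $\pi(H)$ for a sheet $H$ of that route incident to the link. The normalized flow across a link is a coupling of the uniform distributions on its two sheets, with two exceptions. For a deletion, the distribution on the sheet of $F_i$ is conditioned on satisfying $b_i$, and likewise on the input sheet with $c_0$. For an entry, the distribution on the host is conditioned on $\beta$.

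The sheets are never enumerated. The current sheet is stored as a sequence of at most $L$ routes and positions, and its formula is recovered by replaying the procedures. Masses are computed from the lists of forbidden configurations. Thus a step takes time polynomial in $|\Phi|$, $L$ and $\log\omega_{\mathrm{out}}$. In particular, the chain never evaluates $z$, $r$ or $\kappa$.

\medskip\noindent\underline{Algorithm for sampling solutions of $\Phi$}
\begin{enumerate}
\item Draw a uniform assignment $X$, and order the constraints as $c_1,c_2,\dots$.
\item For each $i$, form the chain $K$ for the constraint set $\{c_1,\dots,c_i\}$, with $c_0=c_i$. Run it for $T$ steps from $X$ on the input sheet. If it ends on the output sheet, replace $X$ by the final assignment. Otherwise stop and output an arbitrary assignment.
\item Output $X$.
\end{enumerate}

\section{Proofs of the main results}\label{sec:main}

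Let $M$ be the total $\pi$-measure of all sheets other than the output sheet.

\begin{lemma}\label{lem:mass}
$M\le\e^{O(L)}$.
\end{lemma}

\begin{proof}
Every sheet has $z(F_H)\le\e^{3pR}\le\e^{90L}$ by Lemma~\ref{lem:safe}(c). A built route has at most $2R+2$ sheets, and $\sum_\beta P(\beta)\le1$ for each type. It therefore suffices to show that $\sum_{\gamma\text{ open}}P(\gamma)\le\e^{O(L)}$.

Fix the length of $\gamma$ and the positions of its $x\le x_{\max}$ non-main children. For each of these children, also fix the type, the list and the index. A child with index $i$ deletes at least $i$ constraints, so the indices sum to at most $R$. The number of choices is at most
\[
L\,2^L\sum_{x\le x_{\max}}6^x\binom Rx\le L\,2^L(6\e D^2\log D)^{x_{\max}}=\e^{O(L)} .
\]
Now sum over the routes, starting at the end of the path. A non-main child contributes a factor of at most $1$. By Lemma~\ref{lem:branch}, a run of $j$ main children contributes at most $3^j\max\psi/\min\psi\le3^jD$. There are at most $x_{\max}+1$ runs, so the sum is at most $3^LD^{x_{\max}+1}=\e^{O(L)}$.
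\end{proof}

Let $\mu_{\mathrm{in}}$ and $\mu_{\mathrm{out}}$ be the uniform distributions on the input and output sheets. Let $\mathcal E$ be the Dirichlet form of $K$ with respect to $\hat\pi=\pi/(\omega_{\mathrm{out}}+M)$.

\begin{lemma}\label{lem:compare}
Every function $f$ on the points of the sheets with $|f|\le1$ satisfies
\[
|\mu_{\mathrm{in}}(f)-\mu_{\mathrm{out}}(f)|\le O(DL)\,\e^{-\Omega(\zeta L)}+\e^{O(L)}\sqrt{(\omega_{\mathrm{out}}+M)\,\mathcal E(f)} .
\]
\end{lemma}

\begin{proof}
For a link $\ell$, let $\nabla_\ell$ be the mean absolute change of $f$ under the normalized flow across $\ell$. Each hosted path $\gamma$, with last state $(F,c)$, corresponds to the deletion link $\ell(\gamma)$ between its host and a sheet with formula $F+c$. Let $I(\gamma)$ be the absolute difference between the averages of $f$ on these two sheets. We must bound $I$ at the empty path.

Let $g$ be the restriction of $f$ to the host of $\gamma$. Then
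\[
I(\gamma)\le\nabla_{\ell(\gamma)}+|\mu_F(g)-\mu_{F+c}(g)|\le\nabla_{\ell(\gamma)}+2r(\gamma).
\]
We use the last bound when $\gamma$ is not open. When $\gamma$ is open, call a route \emph{cheap} if
\[
\kappa(\gamma)+\rho\,\size(\beta)/4\le\rho R/8 .
\]
Cheap routes are built. Apply~\eqref{eq:identity}, with $y$ equal to the average of $f$ on the auxiliary sheet, and telescope along each cheap route. This gives
\[
I(\gamma)\le\nabla_{\ell(\gamma)}+\sum_{\beta\text{ cheap}}a_\beta\Bigl(\sum_{\ell}\nabla_\ell+\sum_{\gamma'}I(\gamma')\Bigr)+2\sum_{\beta\text{ not cheap}}a_\beta .
\]
Here $\ell$ ranges over the entry, swap and exit of $\beta$, and $\gamma'$ ranges over the extensions of $\gamma$ by a child on $\beta$. Iterating from the empty path produces three kinds of terms.

\emph{Paths that are not open.} These have $|\gamma|=L$ or $x(\gamma)>x_{\max}$. By Corollary~\ref{cor:decay}, they contribute at most
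\[
4D(1-\zeta/200)^L+4DL\,\tau^{-x_{\max}/4}=O(DL)\,\e^{-\Omega(\zeta L)} .
\]

\emph{Routes that are not cheap.} Note that $\rho R\ge\tau^{58}L$. By Lemma~\ref{lem:growth} and Corollary~\ref{cor:decay}, these routes contribute at most
\[
2\e^{-\rho R/8}\sum_{|\gamma|<L}a(\gamma)\e^{\kappa(\gamma)}\sum_\beta a_\beta\e^{\rho\,\size(\beta)/4}\le48LD^{2L}\e^{-\rho R/8}\le\e^{-L}.
\]

\emph{Links.} A link on a cheap route $\beta$ of $\gamma$ appears once, with coefficient $a(\gamma)a_\beta$. The numbers $\nu$ along $\gamma$ sum to at most $8\kappa(\gamma)/\rho\le R$, and both lists of $\beta$ have $\nu\le R$. Multiply the bounds of Lemma~\ref{lem:coef} along the path. The values of $z$ telescope, and $z\ge1$ at the root. So every sheet $H$ of the route satisfies
\[
a(\gamma)a_\beta\le4^L\e^{6pR}\,\pi(H)=\e^{O(L)}\pi(H).
\]
Thus the links contribute at most $\e^{O(L)}\sum_\ell\mathrm{cap}(\ell)\nabla_\ell$. We have $\sum_\ell\mathrm{cap}(\ell)\le2M+1$ and $\sum_\ell\mathrm{cap}(\ell)\nabla_\ell^2\le12(\omega_{\mathrm{out}}+M)\mathcal E(f)$. Cauchy--Schwarz and Lemma~\ref{lem:mass} complete the proof.
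\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $|\C|\le D$, a uniform assignment is a solution with probability at least $1-Dp\ge1/2$, and rejection sampling suffices. So assume $D<|\C|\le|\Phi|$. We may also assume $D\ge1/\zeta$.

Consider one insertion. The distribution $\mu_{\mathrm{out}}$ is within $M/\omega_{\mathrm{out}}$ of the stationary distribution $\hat\pi$, and hence so is $\mu_{\mathrm{out}}K^T$. Apply Lemma~\ref{lem:compare} to $f=K^Tg$ for arbitrary $|g|\le1$, and use~\eqref{eq:dirichlet}. We obtain
\[
d_{\mathrm{TV}}(\mu_{\mathrm{in}}K^T,\mu_{\mathrm{out}})\le O(DL)\,\e^{-\Omega(\zeta L)}+\frac{2M}{\omega_{\mathrm{out}}}+\e^{O(L)}\sqrt{\frac{\omega_{\mathrm{out}}+M}{T}} .
\]
Choose $L=O(\zeta^{-1}\log(|\Phi|/\epsilon))$, then $\omega_{\mathrm{out}}=2^{O(L)}$, and then $T=2^{O(L)}$, so that each term is at most $\epsilon/(3|\C|)$. Every initial segment of the constraints satisfies the hypotheses with the same $p$ and $D$. The errors of the $|\C|$ insertions therefore add up to at most $\epsilon$. The running time is $(|\Phi|/\epsilon)^{O(1/\zeta)}$.
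\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
Take $p=2^{-k}$ in the first case and $p=q^{1-k}$ in the second, and let $D=\lfloor(2\e-\zeta)p^{-1/2}\rfloor$. Then~\eqref{eq:main} holds. The constraints are narrow because $k=O(\log D)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Unless $\mathbf{NP}=\mathbf{RP}$, the hard-core partition function has no FPRAS on graphs of maximum degree $\Delta\ge3$ at any activity above $\lambda_c=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$~\cite{SS14,GSV16}. Let $\Delta=\lfloor D/2\rfloor+1$, and let $q$ be the largest integer with $1/(q-1)>\lambda_c$. Then $q\sim\Delta/\e$. Give each vertex the domain $\{1,\dots,q\}$ and forbid the configuration $(1,1)$ on each edge. The dependency degree is at most $D$, and $pD^2=D^2/q^2\to4\e^2$. The number of solutions is $(q-1)^{|V|}$ times the partition function at activity $1/(q-1)$. A sampler would give an FPRAS as in Section~\ref{sec:count}.
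\end{proof}

\section{Proof of contraction}\label{sec:contr}

In this section $s=(F,c)$ is a state, $r=r(s)$ and $m=m_F(c)$. If $s$ is tidy, then $\lambda_0<m\le\lambda_3$, and so
\begin{equation}\label{eq:scales}
\frac1D\le\tau^{30}\sqrt{\frac mD},\qquad m\le\tau^{400}\sqrt{\frac mD},\qquad \sqrt{\frac mD}\le\tau^{1/2}\psi(s).
\end{equation}
Expectations refer to a run of \Probe{} on independent uniform values.

\subsection{The branching estimate}

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
For $b\in\N$, let $k_b$ be the number of members of $\N$ that share a variable with $b$, including $b$ itself. After (P1) no member of $\N$ is fresh, and $c$ is another neighbor of $b$. So $b$ has at most $D-k_b$ fresh neighbors in any main child.

Let $D'=D+D/\tau$, let $m_1(b)$ be the mass of $b$ after (P1), and put
\[
g_b=\frac{\sqrt{m_1(b)\,(D'-k_b)}}{D},\qquad G=\sum_{b\in\N}g_b .
\]
Masses are martingales and the square root is concave. Hence the sum in the lemma is at most $\E[\mathbf 1_{B_c}G]$.

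Since $b$ is fresh in $F$, we have $\E g_b^2\le p(D'-k_b)/D^2$. This gives $\E G\le|\N|\sqrt{pD'}/D$. The variables $g_b$ and $g_{b'}$ are independent when $b$ and $b'$ share no variable. In any case their covariance is at most $(\E g_b^2+\E g_{b'}^2)/2$. Therefore
\[
\mathbf{Var}\,G\le\sum_{b\in\N}k_b\,\E g_b^2\le\frac p{D^2}\sum_{b\in\N}k_b(D'-k_b)\le\frac{p\,|\N|\,D'^2}{4D^2}.
\]
By Cauchy--Schwarz,
\[
\E[\mathbf 1_{B_c}G]\le m\,\E G+\sqrt{m\,\mathbf{Var}\,G}
\le\frac{\sqrt{m|\N|}}D\Bigl(\sqrt{m\,|\N|\,pD'}+\frac{D'\sqrt p}2\Bigr).
\]
The first factor is at most $\psi(s)$, and $m|\N|pD'=O(\lambda_3)=o(1)$.
\end{proof}

\subsection{Irregular outcomes are rare}

\begin{lemma}\label{lem:irr}
Let $s$ be tidy. With sums over the violating outcomes of \Probe,
\[
\sum_\alpha P(\alpha)\le m,\qquad\sum_\alpha P(\alpha)M_\alpha\le Dp,\qquad\sum_\alpha P(\alpha)M'_\alpha\le\tau^{-540}m .
\]
Moreover, $\rirr=O(\tau^{-60})\sqrt{m/D}$.
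\end{lemma}

\begin{proof}
The first bound is immediate. The second holds because the total mass of $\N$ is a martingale that starts at no more than $Dp$.

For the third, note that (P1) touches exactly $\N\cup\A$, and that members of $\A$ have mass $0$ after a violating outcome. Let $b$ be any other constraint. Just before the move that first touches $b$, it is already known that $c$ is violated and that $b$ will be touched. Given this history, the expected final mass of $b$ is $m_F(b)$. So the sum is at most $\E[\mathbf 1_{B_c}\sum_{b\text{ touched}}m_F(b)]$, and Lemma~\ref{lem:small} applies.

Let $N$ be the number of moves in (P3). Then $\lambda_3N$ is at most the sum, over $b\in\N$ and over the moves of (P3) that reveal a variable of $b$, of the mass of $b$ just before the move. Given $b$ and $j$, at most one such move is made while $b$ has exactly $j$ free variables. Its expected contribution is at most $p$ by optional stopping, and it is at most $2^{-j/2}$ if $j>\tau$. Hence $\lambda_3\E N\le(\tau+1)Dp$. If a crowded variable remains at the end, then $\lambda_3N\ge\tau^{92}$, and this has probability at most $\tau^{-90}Dp$.

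Markov's inequality handles the other two ways of being irregular. With Lemma~\ref{lem:small} we get
\[
\rirr\le2\bigl(2\tau^{-90}Dp+\tau^{-480}m\bigr),
\]
and~\eqref{eq:scales} gives the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:contr}}
Comparison with an integral shows that nonnegative numbers $y_i$ satisfy
\begin{equation}\label{eq:riemann}
\sum_iy_i\exp\Bigl(-\frac1\tau\sum_{j\le i}y_j\Bigr)\le\tau .
\end{equation}
For a route $\beta$, let $J_\beta$ be the sum of $r(s')\e^{-\kappa(s')/\tau}$ over its rough children. A child whose constraint $b_i$ is not active has $r(s')\le2\tau^{-57}h_{F_0}(b_i)$, by Lemma~\ref{lem:safe}(a) and~\eqref{eq:h}. By~\eqref{eq:riemann}, such children contribute at most $2\tau^{-56}$ per list. Rough children with active constraints occur only in type 1. Their total mass is at most $\tau^{-60}$ in the forward list and at most $\tau^{-540}$ in the backward list. Hence every route satisfies
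\begin{equation}\label{eq:J}
J_\beta\le5\tau^{-56}.
\end{equation}
We split the sum in the lemma into three parts.

\medskip\noindent\emph{Routes of types 2 and 3.}
A tidy child on such a route has mass at most $\lambda_1$, so $\psi(s')\le2\tau^{45}/D$. By~\eqref{eq:h} and~\eqref{eq:riemann}, the tidy children of one route satisfy
\[
\sum r(s')\e^{-\kappa(s')/\tau}\le\tau,\qquad\sum\e^{-\kappa(s')/\tau}\le\tau^4D .
\]
By Cauchy--Schwarz, the sum of $\val(s')\e^{-\kappa(s')/\tau}$ over them is at most $2\tau^{25}$. The rough children add $\tau^{26}J_\beta=o(1)$. The coefficients of all routes of these two types sum to $2\rirr/(1-r)$. Including the factor $\tau^{1/2}$, this part is therefore $O(\tau^{25.5})\,\rirr$.

If $s$ is rough, there are no other routes, and the bound is $O(\tau^{-1/2})\val(s)$. This proves the lemma for rough states. From now on let $s$ be tidy. By Lemma~\ref{lem:irr} and~\eqref{eq:scales},
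\[
\rirr\le\sqrt{r\,\rirr}=O(\tau^{-29})\val(s),
\]
so this part is $o(1)\val(s)$.

\medskip\noindent\emph{Rough children on routes of type 1.}
No constraint is exposed in $F$. So a constraint exposed in $F^\beta$ has a neighbor that is touched and active in $F^\beta$. There are thus at most $D(M_\beta+M'_\beta)/\lambda_0$ exposed constraints, each of mass at most $p$. All other members of the two lists are touched. Lemmas~\ref{lem:safe}(a) and~\ref{lem:small} now give
\[
J_\beta=O(\tau^{60})\bigl(M_\beta+M'_\beta+\tau^{-540}\bigr).
\]
Combining this with~\eqref{eq:J} and Lemma~\ref{lem:irr},
\[
\sum_{\text{type }1}P(\beta)J_\beta^2
=O\Bigl(\min\Bigl\{\tau^{-112}m,\ \frac{\tau^4}D+\tau^{-536}m\Bigr\}\Bigr)
=O(\tau^{-54})\sqrt{\frac mD}.
\]
The last step uses $\min\{A,B+C\}\le\sqrt{AB}+C$ and~\eqref{eq:scales}. Recall that $\mu_F(\beta)\le2P(\beta)$ and $\sum_{\text{type }1}\mu_F(\beta)\le r$. By Cauchy--Schwarz, this part is at most
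\[
2\tau^{26.5}\sum_{\text{type }1}\mu_F(\beta)J_\beta
=O(\tau^{26.5})\sqrt{r\,\tau^{-53.5}\,\psi(s)}=O(\tau^{-1/4})\val(s).
\]

\medskip\noindent\emph{Main children.}
For a route $\beta$ of type 1, let $t_\beta$ and $\Psi_\beta$ be the sums of $r(s')$ and $\psi(s')$ over its main children. Their values sum to at most $\sqrt{t_\beta\Psi_\beta}$. Let $n_\beta$ be the number of exposed constraints of $F^\beta$. These precede the main children in the list, so every main child has
\[
\e^{-\kappa(s')/\tau}\le\e^{-\rho n_\beta/\tau}\le\e^{-3pn_\beta}.
\]
The forward list gives $z(F^\beta)\le\e^{-t_\beta}z(\sigma,S_\beta)$. Lemmas~\ref{lem:safe}(b) and~\ref{lem:small} give $z(\sigma,S_\beta)\le(1+o(1))\e^{3pn_\beta}z(F)$. Hence
\[
\mu_F(\beta)\,\e^{-3pn_\beta}\le(1+o(1))\,P(\beta)\,\e^{-t_\beta}.
\]
By Cauchy--Schwarz, the inequality $t\e^{-t}\le1/\e$ and Lemma~\ref{lem:branch}, this part is at most
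\begin{align*}
\frac1{1-r}\sum_\beta\mu_F(\beta)\,\e^{-3pn_\beta}\sqrt{t_\beta\Psi_\beta}
&\le(1+o(1))\Bigl(r\sum_\beta P(\beta)\,t_\beta\e^{-t_\beta}\,\Psi_\beta\Bigr)^{1/2}\\
&\le(1+o(1))\Bigl(\frac{D\sqrt p}{2\e}\Bigr)^{1/2}\val(s).
\end{align*}
Finally,
\[
\Bigl(\frac{D\sqrt p}{2\e}\Bigr)^{1/2}=\Bigl(1-\frac{\zeta}{4\e^2}\Bigr)^{1/4}\le1-\frac\zeta{120}.
\]
Adding the three parts proves the lemma for large $D$.\qed

\section{Proof of the growth bound}\label{sec:growth}

Give each constraint of $F=(\sigma,S)$ a \emph{credit}. A pinned constraint $b$ has credit $h_F(b)$. A fresh constraint with exposure $y$ has credit $\rho\min(1,y/\lambda_2)$. Thus an exposed constraint also has credit $h_F(b)$. Deleting constraints never increases the credit of those that remain. Let $\Pi(F)$ be the total credit.

\subsection{Revealing creates little credit}

\begin{lemma}\label{lem:credit}
For every state $(F,c)$ and each type, the routes of that type satisfy
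\[
\sum_\beta P(\beta)\,\e^{2\Pi(F^\beta)}\le2\,\e^{2\Pi(F)} .
\]
\end{lemma}

\begin{proof}
Run the procedures on independent uniform values, and consider one move, conditioned on the past. Let $W$ be the set of constraints of $S$ that contain a variable revealed in this move. The revealed variables all belong to one constraint, so $|W|\le D+1$. Let $y$ be the sum of $u(b)$ over the pinned members of $W$ before the move. Let $y'$ be the sum of $u(b)$ over all of $W$ after it. Both are at most $2\tau^{-2}$. Put
\[
\xi=\Bigl(1+\frac1{4\tau}\Bigr)y'-y+(D+1)\rho .
\]
The move increases the total credit of the pinned constraints by at most $\xi-y'/(4\tau)$.

Suppose that $b\in W$ is pinned and has at most $\tau$ free variables. It loses at least one of them, and $\min(\cdot,\lambda_0)$ is concave. So the expected new value of $u(b)$ is at most $1-1/\tau$ times the old value. Every other $b\in W$ has mass at most $p$, so the expected new value of $u(b)$ is at most $\rho$. Hence
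\[
\E y'\le(1-1/\tau)y+(D+1)\rho .
\]
Using $\e^t\le1+(1+5\tau^{-2})t$ for $0\le t\le5\tau^{-2}$, we obtain
\begin{equation}\label{eq:move}
\E\,\e^{2\xi}\le\exp\Bigl(\bigl(2+\tfrac1\tau\bigr)\E y'-2y+2(D+1)\rho\Bigr)\le\exp\Bigl(5D\rho-\frac y\tau\Bigr).
\end{equation}
Here $D\rho\le30\tau^{58}/D$. We apply~\eqref{eq:move} to each kind of move.
\begin{itemize}
\item A move (C2) has $y\ge\tau^{87}/D$ by~\eqref{eq:h}. So $\E\,\e^{2\xi}\le1$.
\item A move (C1) makes the formula dead with probability at least $\lambda_1$, and always $\e^{2\xi}\ge1/2$. So $\E[\e^{2\xi}\mathbf 1_{\text{not dead}}]\le\e^{5D\rho}-\lambda_1/2\le1$.
\item \Probe{} makes at most $D\tau^{-700}$ moves. Their factors $\e^{5D\rho}$ multiply to $1+o(1)$.
\end{itemize}
Multiplying over the moves of a run gives
\[
\sum_\beta P(\beta)\exp\Bigl(2\sum_{\text{moves}}\xi\Bigr)\le1+o(1).
\]

It remains to show that $\Pi(F^\beta)-\Pi(F)\le\sum\xi+o(1)$, and for this we account for the fresh constraints. Their exposures increase only through touched constraints that are active in $F^\beta$. Each such constraint $b$ adds at most $\rho D\,m_{F^\beta}(b)/\lambda_2$ to their total credit. For type 1, these amounts sum to at most
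\begin{equation}\label{eq:exposure}
\rho D(M_\beta+M'_\beta)/\lambda_2=O(\tau^{-12}).
\end{equation}
For types 2 and 3, the amount for $b$ is at most $\rho D\lambda_1/\lambda_2=O(\tau^{-12}/D)$. By~\eqref{eq:h} this is at most $u_{F^\beta}(b)/(4\tau)$. It is therefore covered by the spare term $y'/(4\tau)$ of the last move that revealed a variable of $b$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:growth}}
Let $d(F)=|\C\setminus S|$. For a state $s=(F,c)$, define
\[
\Theta(s)=\frac{\exp\bigl(2\Pi(F)+\rho\,d(F)/2\bigr)}{z(F)} .
\]
The formula $F$ has at most $\Pi(F)/\rho$ pinned constraints, so $\Theta\ge1$ by Lemma~\ref{lem:safe}(c). At the root, $\Pi=0$, $d=1$ and $z\ge1$, so $\Theta(s_0)\le2$.

We begin with the bound on routes. A constraint counted by $\size(\beta)$ is absent from $S$, or is pinned or exposed in $F^\beta$. So $\rho\,\size(\beta)\le\rho\,d(F)+\Pi(F^\beta)$. Also $z(F^\beta)\le\e^{3p\,\size(\beta)}$ by Lemma~\ref{lem:safe}(c). Therefore
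\[
a_\beta\,\e^{\rho\,\size(\beta)/4}\le\frac{2P(\beta)\,\e^{\rho\,\size(\beta)/2}}{z(F)}\le2P(\beta)\,\e^{2\Pi(F^\beta)-2\Pi(F)}\,\Theta(s).
\]
By Lemma~\ref{lem:credit}, the sum over the three types is at most $12\,\Theta(s)$.

Now let $s'=(F_i,b_i)$ be a child on a route $\beta$, and put $H_i=\sum_{j\le i}h_{F_0}(b_j)\ge\rho i$. By Lemma~\ref{lem:coef} and $3p\le\rho/8$,
\[
a(s')\,\e^{\kappa(s')}\,\Theta(s')\le4P(\beta)\,\e^{Y-2\Pi(F)}\,\Theta(s),
\]
where
\[
Y=\frac{\rho\nu}4+H_i+2\Pi(F_i)+\frac\rho2\bigl(d(F_i)-d(F)\bigr).
\]
We bound $Y$ in three cases.

\emph{Forward lists.} Each listed constraint is pinned or exposed in $F^\beta$. So $\Pi(F_i)\le\Pi(F^\beta)-H_i$. As $\nu=0$ and $d(F_i)-d(F)=i$, we get $Y\le2\Pi(F^\beta)-\rho i/2$.

\emph{Backward lists of types 2 and 3.} All constraints of $F^\circ$ are fresh, so $\Pi(F_i)=0$ and $H_i=\rho i$. Let $t$ be the number of pinned constraints of $F$. Then $d(F_i)-d(F)=t+i$. These $t$ constraints and the $\nu$ listed ones are all pinned or exposed in $F^\beta$, so $\Pi(F^\beta)\ge\rho(t+\nu)$. Since $i\le\nu$,
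\[
Y=\rho\Bigl(\frac\nu4+\frac{3i}2+\frac t2\Bigr)\le2\Pi(F^\beta)-\frac{\rho i}4 .
\]

\emph{Backward lists of type 1.} We compare $h_F(b)$ with the credit in $F$ of each listed constraint $b$. They agree if $b$ is pinned in $F$. By Lemma~\ref{lem:small}, at most $\tau^{-540}/p$ fresh constraints are touched, so their total shortfall is $o(1)$. Every other listed constraint has credit $\rho$ in $F^\beta$. Its shortfall is the credit it gained in passing from $F$ to $F^\beta$, and these gains sum to $o(1)$ by~\eqref{eq:exposure}. Hence $\Pi(F_i)\le\Pi(F)-H_i+o(1)$, and $Y\le2\Pi(F)-\rho i/2+o(1)$.

Fix a type, a direction and an index $i$, and sum over $\beta$. Use Lemma~\ref{lem:credit} in the first two cases and $\sum_\beta P(\beta)\le1$ in the third. The result is at most $8\e^{-\rho i/4}\Theta(s)$. Summing over $i\ge1$ and the six kinds of lists gives at most $192\,\Theta(s)/\rho\le D^2\,\Theta(s)$.\qed

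\begin{thebibliography}{LWYZZ26}

\bibitem[Ach26]{Ach26} D.~Achlioptas. A sampling Lov\'asz local lemma. arXiv:2609.18712, 2026.

\bibitem[AS16]{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem[BGG$^+$19]{BGGGS19} I.~Bez\'akov\'a, A.~Galanis, L.~A. Goldberg, H.~Guo, and D.~\v{S}tefankovi\v{c}. Approximation via correlation decay when strong spatial mixing fails. \emph{SIAM J. Comput.}, 48(2), 2019.

\bibitem[EL75]{EL75} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, 1975.

\bibitem[FGYZ20]{FGYZ20} W.~Feng, H.~Guo, Y.~Yin, and C.~Zhang. Fast sampling and counting $k$-SAT solutions in the local lemma regime. In \emph{STOC}, 2020.

\bibitem[FHY20]{FHY20} W.~Feng, K.~He, and Y.~Yin. Sampling constraint satisfaction solutions in the local lemma regime. arXiv:2011.03915, 2020.

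\bibitem[GJL19]{GJL19} H.~Guo, M.~Jerrum, and J.~Liu. Uniform sampling through the Lov\'asz local lemma. \emph{J. ACM}, 66(3), 2019.

\bibitem[G\v{S}V16]{GSV16} A.~Galanis, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.}, 25(4), 2016.

\bibitem[HSW21]{HSW21} K.~He, X.~Sun, and K.~Wu. Perfect sampling for (atomic) Lov\'asz local lemma. arXiv:2107.03932, 2021.

\bibitem[HWY22]{HWY22} K.~He, C.~Wang, and Y.~Yin. Sampling Lov\'asz local lemma for general constraint satisfaction solutions in near-linear time. arXiv:2204.01520, 2022.

\bibitem[JMP26]{JMP26} V.~Jain, C.~Mizgerd, and H.~T. Pham. A general counting and sampling Lov\'asz local lemma. arXiv:2609.23671, 2026.

\bibitem[JPV21]{JPV21} V.~Jain, H.~T. Pham, and T.~D. Vuong. On the sampling Lov\'asz local lemma for atomic constraint satisfaction problems. Preprint, 2021.

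\bibitem[LWYZZ26]{LWYZZ26} H.~Liu, C.~Wang, Y.~Yin, Y.~Zhang, and C.~Zhou. A counting and sampling Lov\'asz local lemma. arXiv:2608.08616, 2026.

\bibitem[Moi19]{Moi19} A.~Moitra. Approximate counting, the Lov\'asz local lemma, and inference in graphical models. \emph{J. ACM}, 66(2), 2019.

\bibitem[MT10]{MT10} R.~A. Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 57(2), 2010.

\bibitem[SS14]{SS14} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.}, 42(6), 2014.

\bibitem[SS\v{S}Y14]{SSSY17} A.~Sinclair, P.~Srivastava, D.~\v{S}tefankovi\v{c}, and Y.~Yin. Spatial mixing and the connective constant: optimal bounds. arXiv:1410.2595, 2014.

\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\bibitem[WY24]{WY24} C.~Wang and Y.~Yin. A sampling Lov\'asz local lemma for large domain sizes. In \emph{FOCS}, 2024.

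\end{thebibliography}

\end{document}
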